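\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\F}{\mathbf F}
\newcommand{\oQ}{\overline Q}
\newcommand{\E}{\mathbb E}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[The quantitative Oppenheim problem for systems]{The sharp rank condition in the quantitative Oppenheim problem for systems of quadratic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Take $n$ real quadratic forms in $d$ variables, no nontrivial real linear combination of which is rational. We prove the expected asymptotic formula for the number of integer points at which their values lie in a given box, provided that every nontrivial combination has rank greater than $4n$. The previous condition, due to M\"uller, was rank greater than $8n$. For every $n$, the formula can fail at rank $4n$. For nonsingular systems the formula holds when $d>4n$, and in mean square over translates of the box when $d>2n$. We also treat mixed systems of equations and inequalities, and obtain a power saving for algebraic coefficients. The proof turns the integrability of a Gaussian Fourier transform, studied by Cao, Li, Miao and Pang \cite{CLMP}, into a mean value estimate for theta sums with no $\epsilon$-loss.
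\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Values of systems of quadratic forms}

Fix $d,n\ge1$ and a tuple $\Q=(Q_1,\dots,Q_n)$ of linearly independent real quadratic forms in $d$ variables. For $\theta\in\R^n$, let $\oQ(\theta)$ be the Hessian matrix of $\theta\cdot\Q$. In the notation of \cite{CLMP}, the least rank in the real pencil is
$$\mathfrak d_{d,1}(\Q)=\min_{\theta\ne0}\operatorname{rank}\oQ(\theta).$$
Call $\Q$ \emph{totally irrational} if $\theta\cdot\Q$ has rational coefficients only for $\theta=0$. A point is \emph{regular} if the Jacobian matrix of $\Q$ has rank $n$ there. We call $\Q$ \emph{nonsingular} if all its nonzero complex zeros are regular.

Suppose that $\Q$ is totally irrational and has a regular real zero. The quantitative Oppenheim problem asks when there is $c>0$ such that
\begin{equation}\label{opp}
\#\{x\in\Z^d:|x|\le P,\ \Q(x)\in B\}=(c|B|+o(1))P^{d-2n},\qquad P\to\infty,
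\end{equation}
for every box $B\subset\R^n$. We determine the least value of $\mathfrak d_{d,1}(\Q)$ that guarantees \eqref{opp}. It is $4n+1$.

\subsubsection{History of the problem}

For $n=1$, Margulis \cite{Mar} proved that a nondegenerate indefinite irrational form in $d\ge3$ variables has dense values. Eskin, Margulis and Mozes \cite{EMM} proved \eqref{opp} except in signatures $(2,1)$ and $(2,2)$, where it can fail. A Fourier analytic method, which also covers definite forms, was developed by Bentkus and G\"otze \cite{BG} for $d\ge9$. It was brought down to $d\ge5$ by G\"otze \cite{Go} for definite forms, and by Buterus, G\"otze, Hille and Margulis \cite{BGHM} in general.

For $n\ge2$, a general system has a finite stabilizer, so Margulis's argument is not available. Gorodnik \cite{Gor} conjectured an analogue of the Oppenheim conjecture for systems. Cook \cite{Cook} had treated certain pairs of diagonal forms in nine variables. For general forms, the best result known to us is that of M\"uller \cite{Mu1,Mu2}, who obtained density and its quantitative version when
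$$\mathfrak d_{d,1}(\Q)>8n.$$
A pair of forms thus needed at least $17$ variables.

For equations with \emph{integer} coefficients, Rydin Myerson \cite{RM} proved the Hardy--Littlewood formula under the same rank condition. Very recently, Kim and Yeon \cite{KY} reached $d\ge4n+1$ for smooth complete intersections, by combining the circle method with homogeneous dynamics. Their work is the closest to ours in method. We have not compared the two arguments in detail. We claim neither the integer case nor priority for using dynamics to study systems of quadrics.

\subsubsection{Main results on the distribution of values}

Our hypothesis comes from Fourier restriction theory. Put
$$\Delta(\theta):=|\det(I-i\oQ(\theta))|=\prod_{j=1}^d\big(1+\mu_j(\theta)^2\big)^{1/2},$$
where $\mu_j(\theta)$ are the eigenvalues of $\oQ(\theta)$.

\begin{definition}
We set $\sigma(\Q):=\inf\{s>0:\int_{\R^n}\Delta(\theta)^{-s}d\theta<\infty\}$.
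\end{definition}

Let $\widetilde E^{\Q}1$ be the Fourier transform of the Gaussian measure on the graph of $\Q$. Following Mockenhaupt \cite{Mo}, Cao, Li, Miao and Pang \cite[Sections 3 and 7.1]{CLMP} study this function by computing it exactly in terms of $\oQ$. In particular, $\|\widetilde E^{\Q}1\|_p^p\sim\int\Delta^{1-p/2}$, so its critical integrability exponent is $2+2\sigma(\Q)$. They relate it to $\mathfrak d_{d,1}(\Q)$ and to the Christ--Mockenhaupt condition
\begin{equation}\tag{CM}
\int_{\mathbb S^{n-1}}|\det\oQ(\theta)|^{-\gamma}d\theta<\infty\qquad\text{for all }0<\gamma<n/d.
\end{equation}
Parts (a) and (b) of the next proposition follow from their work.

\begin{proposition}\label{sigma}
{\rm(a)} We always have $n/d\le\sigma(\Q)\le n/\mathfrak d_{d,1}(\Q)$.

{\rm(b)} If $\Q$ satisfies {\rm(CM)}, then $\sigma(\Q)=n/d$.

{\rm(c)} If $\Q$ is nonsingular and $d>n$, then $\Q$ satisfies {\rm(CM)}.
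\end{proposition}

We allow linear terms and rational combinations. Let $\F=(F_1,\dots,F_n)$ be $\Q$ plus a tuple of real linear forms. We say that $\F$ has \emph{type} $r$ if $\F':=(F_1,\dots,F_r)$ has integer coefficients, and $\alpha\cdot\F$ has rational coefficients only for $\alpha\in\mathbb Q^r\times\{0\}$. Write $\F=(\F',\F'')$. The $\alpha$ with $\alpha\cdot\F\in\Z[x]$ form a discrete group. Completing a basis of this group to a basis of $\R^n$, we see that every $\F$ has a type after a linear change of the target. Such a change preserves $\sigma(\Q)$.

Let $w\in C_c(\R^d)$ be real, and let $B\subset\R^{n-r}$ be a box. For $b=(b',b'')\in\Z^r\times\R^{n-r}$, define
$$N_P(b):=\sum_{\substack{x\in\Z^d\\ \F'(x)=b',\ \F''(x)\in b''+B}}w(x/P).$$
When $\sigma(\Q)<1/2$, the pushforward of $w(\xi)d\xi$ by $\Q$ has a continuous density $J_w$ (Lemma \ref{J}). The singular series is
$$\mathfrak S(b'):=\sum_{q\ge1}\sum_{\substack{a\in(\Z/q)^r\\(a,q)=1}}S_{a,q}\,e(-a\cdot b'/q),\qquad S_{a,q}:=q^{-d}\sum_{x\in(\Z/q)^d}e(a\cdot\F'(x)/q).$$
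By convention, $\mathfrak S=1$ if $r=0$, and $|B|=1$ if $r=n$.

\begin{theorem}\label{main}
Let $\F$ have type $r$, and let $P\to\infty$.

{\rm(i)} If $\sigma(\Q)<1/4$, then $\sum_{q,a}|S_{a,q}|<\infty$ and, uniformly in $b$,
\begin{equation}\label{asym}
N_P(b)=\big(\mathfrak S(b')\,|B|\,J_w(P^{-2}b)+o(1)\big)P^{d-2n}.
\end{equation}

{\rm(ii)} If $\sigma(\Q)<1/2$ and $r=0$, then
$$\int_{\R^n}\big|P^{2n-d}N_P(P^2y)-|B|J_w(y)\big|^2dy\longrightarrow0.$$
\end{theorem}

Call $\Q$ \emph{Diophantine} if there are $c,A>0$ such that $|\oQ(\alpha)-M|\ge c|M|^{-A}$ for all $\alpha\in\R^n$ and all nonzero integer matrices $M$. Every totally irrational tuple with algebraic coefficients is Diophantine. To see this, apply Liouville's inequality to the squared distance from $M$ to $\oQ(\R^n)$.

\begin{theorem}\label{eff}
Let $\Q$ be Diophantine with $\sigma(\Q)<1/4$, and let $w\in C_c^\infty(\R^d)$, $g\in C_c^\infty(\R^n)$. There is $\kappa>0$ such that, uniformly for $b\in\R^n$ and $P^{-\kappa}\le\delta\le1$,
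$$\sum_{x\in\Z^d}w\Big(\frac xP\Big)g\Big(\frac{\Q(x)-b}{\delta}\Big)=\delta^nP^{d-2n}\Big(J_w(P^{-2}b)\int g+O(P^{-\kappa})\Big).$$
\end{theorem}

\subsubsection{Application to density and gaps}

\begin{corollary}\label{cor}
Let $\Q$ be totally irrational. Assume either that $\mathfrak d_{d,1}(\Q)>4n$, or that $d>4n$ and $\Q$ is nonsingular or satisfies {\rm(CM)}.

{\rm(1)} If $\Q$ has a regular real zero, then \eqref{opp} holds with $c>0$. In particular, $\Q(\Z^d)$ is dense in $\R^n$.

{\rm(2)} Let $K$ be a compact subset of the image under $\Q$ of the regular real points. Then $\operatorname{dist}(P^2y,\Q(\Z^d))\to0$ uniformly for $y\in K$.

If $4n$ is replaced by $2n$ in the hypothesis, then the convergence in {\rm(2)} holds in measure on $K$.
\end{corollary}

Thus nine variables suffice for a nonsingular pair. Part (2) extends to systems the Davenport--Lewis conjecture on gaps, which was proved for one form in \cite{Go}.

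\subsubsection{Sharpness of the hypotheses}

For every $n$, Section \ref{opt} gives a totally irrational tuple with $\mathfrak d_{d,1}(\Q)=4n$ for which \eqref{opp} and \eqref{asym} fail. It also gives one with $d=4n$ satisfying (CM). We do not claim that $d>4n$ is necessary for nonsingular tuples with $n\ge2$, or for density alone. In particular, Gorodnik's conjecture is not resolved here.

\subsection{Mean values of theta sums}

For $w\in C_c^\infty(\R^d)$, put
$$S_P(\alpha,\ell):=\sum_{x\in\Z^d}w(x/P)\,e(\alpha\cdot\Q(x)+\ell\cdot x),\qquad\alpha\in\R^n,\ \ell\in\R^d.$$

\subsubsection{Main result on mean values}

\begin{theorem}\label{mean}
If $p>4\sigma(\Q)$, then for all $P\ge1$ and $\alpha_0\in\R^n$,
$$\int_{\alpha_0+[-1,1]^n}\sup_\ell|S_P(\alpha,\ell)|^p\,d\alpha\lesssim P^{pd-2n}.$$
\end{theorem}

It is essential that no factor $P^\epsilon$ or $\log P$ appears. With integer coefficients, Weyl's inequality saves a power of $P$ on the minor arcs, and this absorbs such a loss. With arbitrary real coefficients, the saving may tend to zero arbitrarily slowly.

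\subsubsection{Proof strategy for Theorem \ref{mean}}

As in \cite{Go,BGHM}, where the case $n=1$ is treated, we bound the theta sum by the height of a lattice in $\R^{2d}$. There are then two steps.

The first is a two-point inequality (Lemma \ref{two}). It bounds the product of the covolumes of one sublattice at two parameters from below by the determinant $\Delta$. This is how the Gaussian computation of \cite{CLMP} enters. Inequalities at two parameters go back to \cite{BG,Mu1,RM}. Those authors apply them to the whole sum, which leads to $8n$. We apply ours to one sublattice at a time.

The second step controls the changes of the smallest sublattice. Here we use the covolume inequality and the concave weights of \cite{EMM}, along a random walk as in \cite{EM}. We stop the walk at the last change, and we place the concavity in the growth exponents. The changes then have a summable cost, and Gronwall's inequality gives a bound with no loss.

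The deduction of Theorem \ref{main} follows the form of the Davenport--Heilbronn method due to Bentkus--G\"otze \cite{BG} and Freeman \cite{Fr}.

\medskip
\noindent\textbf{Outline of the paper.} Section \ref{pre} collects standard tools. Section \ref{pfmean} proves Theorem \ref{mean}, and Section \ref{pfmain} proves Theorems \ref{main} and \ref{eff}. Section \ref{opt} treats optimality. Section \ref{ex} proves Proposition \ref{sigma} and Corollary \ref{cor}.

\medskip
\noindent\textbf{Notations.} We write $e(t)=e^{2\pi it}$ and $\widehat g(\alpha)=\int g(y)e(-\alpha\cdot y)dy$. A box is a product of bounded intervals. Norms $|\cdot|$ are Euclidean, also on exterior powers. For a vector or matrix, $\|\cdot\|$ is the largest distance from an entry to $\Z$. Constants in $\lesssim$ and $\sim$ may depend on $\F$, the weights and the exponents. They never depend on the scales $P,T$, the target $b$, or a lattice.

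\section{Preliminaries}\label{pre}

Since $\theta\mapsto\oQ(\theta)$ is linear and injective,
\begin{equation}\label{triv}
1+|\theta|\lesssim\Delta(\theta)\lesssim(1+|\theta|)^d.
\end{equation}
In particular, $n/d\le\sigma(\Q)<\infty$.

\subsection{The singular integral}

Put $I_w(\theta):=\int w(\xi)e(\theta\cdot\Q(\xi))d\xi$.

\begin{lemma}\label{J}
For $w\in C_c^\infty(\R^d)$ we have $|I_w|\lesssim\Delta^{-1/2}$. If $\sigma(\Q)<1/2$, then $J_w$ exists and belongs to $C_c(\R^n)$ for every $w\in C_c(\R^d)$, and $J_w=\widehat{I_w}$ for smooth $w$. If also $w\ge0$ and $w(\xi)>0$ at a regular point $\xi$, then $J_w(\Q(\xi))>0$.
\end{lemma}

\begin{proof}
As in \cite[Section 3]{CLMP}, diagonalizing $\oQ(\theta)$ gives
$$\Big|\int e^{-|\xi|^2/2}e(\theta\cdot\Q(\xi)+y\cdot\xi)\,d\xi\Big|\le(2\pi)^{d/2}\Delta(2\pi\theta)^{-1/2}$$
for all $y$. Fourier inversion for $w(\xi)e^{|\xi|^2/2}$ yields the first claim. If $\sigma(\Q)<1/2$, then $I_w\in L^1$, so the pushforward has the continuous density $\widehat{I_w}$.

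For smooth weights, $|w|\le\epsilon w_0$ implies $|J_w|\le\epsilon J_{w_0}$. Uniform approximation therefore handles continuous $w$. In the last claim, the implicit function theorem gives a positive lower bound for $J_w$ almost everywhere near $\Q(\xi)$, and continuity finishes the proof.
\end{proof}

\subsection{Heights of lattices}

Let $V=\R^d\times\R^d$. For a discrete subgroup $L\subset V$ with basis $v_1,\dots,v_i$, write $|L|=|v_1\wedge\dots\wedge v_i|$, and set $|\{0\}|=1$. For a unimodular lattice $\Lambda\subset V$, define
$$h_i(\Lambda):=\max\{|L|^{-1}:L\subset\Lambda,\ \operatorname{rank}L=i\},\qquad h(\Lambda):=\max_{0\le i\le2d}h_i(\Lambda).$$
Thus $h_0=h_{2d}=1$. We use two standard facts, for which see \cite[Lemmas 3.1 and 5.6]{EMM}:
\begin{gather}
\#\{z\in\Lambda:|z|\le R\}\lesssim R^{2d}h(\Lambda)\qquad(R\ge1),\label{lip}\\
|L|\,|L'|\ge|L\cap L'|\,\big|\Lambda\cap\operatorname{span}(L+L')\big|\qquad(L,L'\subset\Lambda\text{ primitive}).\label{sub}
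\end{gather}
Define linear maps of $V$ by
$$a_T(x,y):=(x/T,Ty),\qquad u(\alpha)(x,y):=(x,y+\oQ(\alpha)x).$$
They satisfy $u(\alpha)u(\alpha')=u(\alpha+\alpha')$ and $u(\alpha)a_T=a_Tu(T^{-2}\alpha)$.

\subsection{Weyl differencing}

Let $w$ be smooth. Square $|S_P|$, denote the difference of the two summation variables by $k$, and apply Poisson summation in the remaining variable. This gives
\begin{equation}\label{weyl}
|S_P(\alpha,\ell)|^2\lesssim P^d\sum_{|k|\lesssim P}\sum_{m\in\Z^d}\big(1+P|\oQ(\alpha)k+m|\big)^{-2d-1}.
\end{equation}
By \eqref{lip} and a dyadic decomposition,
\begin{equation}\label{theta}
\sup_\ell|S_P(\alpha,\ell)|^2\lesssim P^d\,h\big(a_Pu(\alpha)\Z^{2d}\big).
\end{equation}
We also need the following well-known form of Weyl's inequality.

\begin{lemma}\label{inv}
There is $C_0=C_0(d,w)$ with the following property. Suppose that $0<\eta\le1/2$, $P\ge\eta^{-C_0}$ and $|S_P(\alpha,\ell)|\ge\eta P^d$. Then some positive integer $q\le\eta^{-C_0}$ satisfies
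$$\|q\oQ(\alpha)\|\le\eta^{-C_0}P^{-2},\qquad\|q\ell\|\le\eta^{-C_0}P^{-1}.$$
\end{lemma}

\begin{proof}
Let $E_1,E_2,\dots$ denote suitable fixed powers of $1/\eta$. The inner sum in \eqref{weyl} is $O((1+P\|\oQ(\alpha)k\|)^{-1})$. Hence at least $P^d/E_1$ vectors $|k|\lesssim P$ satisfy $\|\oQ(\alpha)k\|\le E_1/P$.

Fix an entry $\vartheta$ of $\oQ(\alpha)$. Pigeonhole these vectors onto a line in the corresponding coordinate direction and take differences. We obtain a set $\mathcal T$ of at least $P/E_2$ integers $|t|\lesssim P$ with $\|t\vartheta\|\le E_2/P$. Two of them differ by some $1\le q_\vartheta\le E_3$, so $\epsilon:=\|q_\vartheta\vartheta\|\le2E_2/P$.

Cover $\mathcal T$ by at most $E_4$ progressions of step $q_\vartheta$, each with at most $P/(4E_2)$ terms. One of these contains two elements of $\mathcal T$ that differ by $mq_\vartheta$, where $P/E_5\le m\le P/(4E_2)$. Since $m\epsilon\le1/2$, we have $m\epsilon=\|mq_\vartheta\vartheta\|\le2E_2/P$. Thus $\epsilon\le E_6P^{-2}$.

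Take $q=2\prod_\vartheta q_\vartheta$. Then $\oQ(\alpha)=2M/q+O(E_7P^{-2})$ with $M$ symmetric and integral. The factor $e(x^TMx/q)$ is constant on residue classes modulo $q$. Summation by parts in $x_i$ on each class gives $|S_P(\alpha,\ell)|\le E_8P^{d-1}\|q\ell_i\|^{-1}$, which yields the second bound.
\end{proof}

\section{The proof of Theorem \ref{mean}}\label{pfmean}

Throughout this section, $\mathcal C=[-2,2]^n$.

\subsection{A two-point inequality}

\begin{lemma}\label{two}
For $T\ge1$, $\alpha,\alpha'\in\mathcal C$ and $v\in\bigwedge^iV$,
$$|a_Tu(\alpha)v|\,|a_Tu(\alpha')v|\gtrsim T^{-2d}\Delta\big(T^2(\alpha-\alpha')\big)|v|^2.$$
\end{lemma}

\begin{proof}
Put $g=a_T$, $g'=a_Tu(\alpha-\alpha')$ and $v'=u(\alpha')v$. Then $|v'|\sim|v|$, and the left side equals $|gv'||g'v'|$.

Let $\mu_j=O(1)$ be the eigenvalues of $\oQ(\alpha-\alpha')$. An orthonormal eigenbasis splits $V$ into $d$ mutually orthogonal planes $V_j$, each invariant under $g$ and $g'$. On $V_j$, both maps have determinant one, their inverses have norm $O(T)$, and
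$$g'g^{-1}=\begin{pmatrix}1&0\\T^2\mu_j&1\end{pmatrix}.$$
The singular values of this matrix are $s_j$ and $s_j^{-1}$, where $s_j\sim(1+T^4\mu_j^2)^{1/2}$. So $V_j$ has a basis $e_j,f_j$ such that $ge_j,gf_j$ are orthonormal, while $g'e_j,g'f_j$ are orthogonal of lengths $s_j,s_j^{-1}$.

Applying $g^{-1}$ to $ge_j$ gives $|e_j|\lesssim T$. Applying $g'^{-1}$ to $g'f_j$ gives $|f_j|\lesssim T/s_j$. Consequently,
\begin{equation}\label{plane}
|z|^2\lesssim\frac{T^2}{s_j}\,|gz|\,|g'z|
\end{equation}
for $z=e_j$ and $z=f_j$. The same holds for $z=1$ and $z=e_j\wedge f_j$, because these are fixed by $g,g'$ and $s_j\lesssim T^2$.

The wedge products of the $e_j,f_j$ form a basis $(z_I)$ of $\bigwedge^iV$. Both families $(gz_I)$ and $(g'z_I)$ are orthogonal. Norms multiply across the planes, so \eqref{plane} gives $|z_I|^2\lesssim D|gz_I||g'z_I|$, where
$$D=\prod_j\frac{T^2}{s_j}\sim\frac{T^{2d}}{\Delta(T^2(\alpha-\alpha'))}.$$
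Write $v'=\sum c_Iz_I$. By Cauchy--Schwarz,
$$|v'|^2\lesssim\sum_Ic_I^2|z_I|^2\lesssim D\sum_I|c_Igz_I|\,|c_Ig'z_I|\le D\,|gv'|\,|g'v'|.\qedhere$$
\end{proof}

Fix $\beta>\beta_0>2\sigma(\Q)$, and define
$$c:=\frac{\beta-\beta_0}d,\qquad\rho_i:=\beta d-2n-c(i-d)^2\quad(0\le i\le2d).$$
Since $\sigma(\Q)\ge n/d$, these exponents satisfy
\begin{equation}\label{conc}
\rho_i\ge\beta_0d-2n>0,\qquad\tfrac12(\rho_{i-j}+\rho_{i+j})=\rho_i-cj^2.
\end{equation}

\begin{lemma}\label{one}
For $T\ge1$ and nonzero $v\in\bigwedge^iV$,
$$\int_{\mathcal C}|a_Tu(\alpha)v|^{-\beta}d\alpha\lesssim T^{\rho_i}|v|^{-\beta}.$$
\end{lemma}

\begin{proof}
Normalize $|v|=1$, and let $\alpha'$ minimize $\phi(\alpha):=|a_Tu(\alpha)v|$ on $\mathcal C$. Then $\phi(\alpha)^2\ge\phi(\alpha)\phi(\alpha')$. Since $\beta_0/2>\sigma(\Q)$, Lemma \ref{two} gives
$$\int_{\mathcal C}\phi^{-\beta_0}\lesssim T^{\beta_0d}\int_{\R^n}\Delta\big(T^2(\alpha-\alpha')\big)^{-\beta_0/2}d\alpha\lesssim T^{\beta_0d-2n}.$$
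The least singular value of $a_T$ on $\bigwedge^iV$ is $T^{-(d-|i-d|)}$, so $\phi\gtrsim T^{-(d-|i-d|)}$. Hence
$$\int_{\mathcal C}\phi^{-\beta}\lesssim T^{\beta d-2n-(\beta-\beta_0)|i-d|}\le T^{\rho_i}.\qedhere$$
\end{proof}

\subsection{From one sublattice to the height}

\begin{proposition}\label{height}
If $\beta>2\sigma(\Q)$, then for every unimodular lattice $\Lambda\subset V$ and $P\ge1$,
$$\int_{[-1,1]^n}h(a_Pu(\alpha)\Lambda)^\beta d\alpha\lesssim P^{\beta d-2n}h(\Lambda)^\beta.$$
\end{proposition}

\begin{proof}
Let $\alpha_1,\alpha_2,\dots$ be independent and uniformly distributed in $\mathcal C$. Put $g_m=a_2u(\alpha_m)$, $G_m=g_m\cdots g_1$ and $\Lambda_m=G_m\Lambda$, with $G_0=I$. For $k<m$ we have
\begin{equation}\label{walk}
g_m\cdots g_{k+1}=a_{2^{m-k}}u(\alpha_{k+1})u(\tau),\qquad\tau=\sum_{l=k+2}^m4^{k+1-l}\alpha_l\in[-1,1]^n.
\end{equation}
Let $\omega\ge1$ bound the norms of $(a_2u(\alpha))^{\pm1}$, $\alpha\in\mathcal C$, on all exterior powers. We will estimate
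$$y_i(m):=\E\,h_i(\Lambda_m)^\beta.$$

Fix $0<i<2d$. In the sums below, $j$ runs over $1\le j\le\min(i,2d-i)$. Enumerate the primitive sublattices of $\Lambda$ of rank $i$, and let $L_m$ be the first one that minimizes $|G_mL|$. It depends measurably on $\alpha_1,\dots,\alpha_m$ alone.

Suppose that $L_k\ne L_{k-1}$. By minimality at time $k-1$,
$$|G_kL_{k-1}|\le\omega|G_{k-1}L_{k-1}|\le\omega|G_{k-1}L_k|\le\omega^2|G_kL_k|.$$
These two sublattices have intersection of rank $i-j$ and sum of rank $i+j$, for some $j\ge1$. Applying \eqref{sub} in $\Lambda_k$ gives
$$h_i(\Lambda_k)^2\le\omega^2h_{i-j}(\Lambda_k)h_{i+j}(\Lambda_k).$$
Each height changes by a factor at most $\omega$ in one step. Therefore
\begin{equation}\label{change}
h_i(\Lambda_k)^\beta\le W_k:=\omega^{2\beta}\sum_j\big(h_{i-j}(\Lambda_{k-1})h_{i+j}(\Lambda_{k-1})\big)^{\beta/2}
\end{equation}
whenever $L_k\ne L_{k-1}$. Set also $W_0:=h(\Lambda)^\beta$.

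Given $m$, let $k\le m$ be the last time at which $L_k\ne L_{k-1}$, or $k=0$ if there is none. Then $L_m=L_k$ and $h_i(\Lambda_k)^\beta\le W_k$. Summing over all possible values of $k$, we obtain the pointwise inequality
$$h_i(\Lambda_m)^\beta\le\sum_{k=0}^mW_k\Big(\frac{|G_kL_k|}{|G_mL_k|}\Big)^\beta.$$
In a term with $k<m$, the objects $W_k$, $L_k$, $G_k$ and the vector $\tau$ of \eqref{walk} do not depend on $\alpha_{k+1}$. Moreover, $u(\tau)^{\pm1}$ is bounded. Integrating first in $\alpha_{k+1}$ by Lemma \ref{one}, we find that this term has expectation $\lesssim2^{(m-k)\rho_i}\E W_k$. The same is trivially true for $k=m$.

Now apply Cauchy--Schwarz to \eqref{change} and shift the index $k$ by one:
\begin{equation}\label{rec}
y_i(m)\lesssim2^{m\rho_i}h(\Lambda)^\beta+\sum_{k=0}^{m-1}2^{(m-k)\rho_i}\sum_j\big(y_{i-j}(k)y_{i+j}(k)\big)^{1/2}.
\end{equation}
Let $z_m:=\max_{0\le i\le2d}2^{-m\rho_i}y_i(m)$. By \eqref{conc}, each square root in \eqref{rec} is at most $2^{k\rho_i}2^{-ck}z_k$. For $i=0,2d$ we have $2^{-m\rho_i}y_i(m)\le1\le h(\Lambda)^\beta$. Thus, with $C$ independent of $m$ and $\Lambda$,
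$$z_m\le Ch(\Lambda)^\beta+C\sum_{k<m}2^{-ck}z_k.$$
By induction on $m$,
$$z_m\le Ch(\Lambda)^\beta\prod_{k<m}(1+C2^{-ck})\lesssim h(\Lambda)^\beta.$$
It follows that $\E\,h(\Lambda_m)^\beta\lesssim2^{m(\beta d-2n)}h(\Lambda)^\beta$.

For $m\ge1$, \eqref{walk} gives $G_m=a_{2^m}u(\alpha_1+\tau)$, and $\alpha_1+\tau$ has density $4^{-n}$ on $[-1,1]^n$. This proves the proposition for $P=2^m$. Changing $P$ by a factor at most $2$ changes $h$ by a bounded factor.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mean}]
The nonzero vectors of $\Lambda=u(\alpha_0)\Z^{2d}$ have length at least $1$. By Minkowski's theorem, $h(\Lambda)\lesssim1$ uniformly in $\alpha_0$. Combine \eqref{theta} with Proposition \ref{height} for $\beta=p/2$.
\end{proof}

\section{The proofs of Theorems \ref{main} and \ref{eff}}\label{pfmain}

\subsection{Major and minor arcs}

Let $w$ be smooth, and put
$$S(\alpha):=\sum_{x\in\Z^d}w(x/P)e(\alpha\cdot\F(x)),\qquad\alpha=(\alpha',\alpha'')\in\mathbb T^r\times\R^{n-r}.$$
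This equals $S_P(\alpha,\ell)$ for some $\ell$ depending on $\alpha$, so Theorem \ref{mean} applies to it. Let $\mathfrak M(L)$ be the union of the balls of radius $LP^{-2}$ about the points $(a/q,0)$ with $q\le L$ and $(a,q)=1$. For fixed $L$ and large $P$, these balls are disjoint. Splitting $x$ into residue classes and using Riemann sums, we get
\begin{equation}\label{major}
P^{-d}S\big((a/q,0)+P^{-2}\theta\big)\longrightarrow S_{a,q}I_w(\theta)\qquad\text{uniformly for }|\theta|\le L.
\end{equation}

\begin{lemma}\label{minor}
Let $K\subset\R^{n-r}$ be compact and $0<\eta\le1/2$. There is $L$ such that, for all large $P$, we have $|S|<\eta P^d$ on $(\mathbb T^r\times K)\setminus\mathfrak M(L)$.
\end{lemma}

\begin{proof}
Suppose that $\alpha\in[0,1]^r\times K$ and $|S(\alpha)|\ge\eta P^d$. By Lemma \ref{inv}, there are $q=O_\eta(1)$ and $G\in\Z[x]$, of degree at most two and with $G(0)=0$, such that $2q\,\alpha\cdot\F-G$ has quadratic coefficients $O_\eta(P^{-2})$ and linear coefficients $O_\eta(P^{-1})$. The pair $(q,G)$ lies in a finite set independent of $P$.

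A polynomial outside the real span of $F_1,\dots,F_n$ has positive distance from that span. So for large $P$ we must have $G=2q\,\alpha^*\cdot\F$, with $\alpha^*$ in a fixed finite set. Since $\F$ has type $r$, we have $\alpha^*\in\mathbb Q^r\times\{0\}$. The injectivity of $\oQ$ gives $|\alpha-\alpha^*|=O_\eta(P^{-2})$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

We first take $w$ smooth, and replace $1_B$ by a continuous $g\in L^1(\R^{n-r})$ such that $\widehat g$ has compact support. Then
\begin{equation}\label{circle}
N_P(b)=\int_{\mathbb T^r\times\R^{n-r}}S(\alpha)\widehat g(\alpha'')e(-\alpha\cdot b)\,d\alpha.
\end{equation}
Let $t=1$ in case (i) and $t=2$ in case (ii), and choose $4\sigma(\Q)<p<t$. Fix $\eta$, and take any $L$ at least as large as in Lemma \ref{minor} for $K=\operatorname{supp}\widehat g$. For large $P$, Theorem \ref{mean} gives
\begin{equation}\label{small}
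\int_{\mathfrak M(L)^c}|S\widehat g|^t\lesssim(\eta P^d)^{t-p}P^{pd-2n}=\eta^{t-p}P^{td-2n},
\end{equation}
with a constant independent of $\eta$ and $L$.

Consider (i). Apply Theorem \ref{mean} with exponent $1$ to a nonzero weight $w_0\ge0$, and let $P\to\infty$ in \eqref{major}. This shows that
$$\sum_{q\le L}\sum_a|S_{a,q}|\int_{|\theta|\le1}|I_{w_0}|\lesssim1$$
uniformly in $L$. Hence $\sum_{q,a}|S_{a,q}|<\infty$. Again by \eqref{major}, the contribution of $\mathfrak M(L)$ to $P^{2n-d}N_P(b)$ is
$$\widehat g(0)\sum_{q\le L}\sum_aS_{a,q}e(-a\cdot b'/q)\int_{|\theta|\le L}I_w(\theta)e(-P^{-2}\theta\cdot b)\,d\theta+o(1),$$
uniformly in $b$. The series and the integral converge absolutely as $L\to\infty$. Letting $P\to\infty$, then $L\to\infty$, and then $\eta\to0$, we obtain \eqref{asym} with $\int g$ in place of $|B|$.

Consider (ii). By \eqref{circle} and Plancherel's theorem, the integral to be estimated equals
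$$\int_{\R^n}\big|P^{-d}S(P^{-2}\theta)\widehat g(P^{-2}\theta)-I_w(\theta)\widehat g(0)\big|^2d\theta.$$
The part $|\theta|\le L$ tends to zero by \eqref{major}. By \eqref{small}, the rest is $\lesssim\eta^{2-p}+\int_{|\theta|>L}|I_w|^2$. We take limits in the same order as before.

It remains to remove the assumptions on $g$ and $w$. Given $\epsilon>0$, there are functions $g_-\le1_B\le g_+$ of the above kind with $\int(g_+-g_-)<\epsilon$. Indeed, first enclose $1_B$ between two functions in $C_c^\infty$. Approximate these in the Schwartz topology by real functions with compactly supported Fourier transform. Then absorb the errors by subtracting or adding a small multiple of $\prod_jk(y_j)$, where
$$k(y)=\frac{\sin^2\pi y}{y^2}+\frac{\cos^2\pi y}{(y+1/2)^2}\gtrsim(1+|y|)^{-2}.$$
Since $\mathfrak S$ is bounded and $J_w\in C_c$, this proves (i) and (ii) for $1_B$ and smooth $w\ge0$. By linearity they hold for all smooth $w$.

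Finally, approximate $w\in C_c$ by smooth $w_1$ with $|w-w_1|\le\epsilon w_0$, where $w_0\ge0$ is a fixed smooth weight. The changes in $N_P$ and $J_w$ are at most $\epsilon$ times the corresponding quantities for $w_0$. \qed

\subsection{Proof of Theorem \ref{eff}}

Here $\F=\Q$, and we may assume that $P$ is large. The sum equals $\delta^n$ times
\begin{equation}\label{effint}
\int_{\R^n}S(\alpha)\widehat g(\delta\alpha)e(-\alpha\cdot b)\,d\alpha.
\end{equation}
Fix $4\sigma(\Q)<p<1$. Let $\tau>0$ be small in terms of $n,A,C_0$, and put
$$\eta=P^{-\tau},\qquad L=P^{(C_0+1)\tau},\qquad\kappa=\frac{(1-p)\tau}{4(n+1)}.$$
The region $|\alpha|>P^\tau$ is negligible, because $\widehat g$ is a Schwartz function and $\delta P^\tau\ge P^{\tau/2}$.

Suppose that $|\alpha|\le P^\tau$ and $|S(\alpha)|\ge\eta P^d$. Lemma \ref{inv} gives $q\ge1$ and an integer matrix $M$ with $|M|\lesssim L$ and $|\oQ(q\alpha)-M|\lesssim P^{C_0\tau-2}$. For small $\tau$, the Diophantine condition forces $M=0$, and hence $|\alpha|\le LP^{-2}$. We now apply Theorem \ref{mean} on each unit cube and sum against $\widehat g(\delta\,\cdot)$. It follows that the region $LP^{-2}<|\alpha|\le P^\tau$ contributes $O(\delta^{-n}\eta^{1-p}P^{d-2n})$ to \eqref{effint}.

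For $|\theta|\le L$, a Riemann sum gives
$$P^{-d}S(P^{-2}\theta)\widehat g(\delta P^{-2}\theta)=I_w(\theta)\widehat g(0)+O(L/P).$$
By Lemma \ref{J} and \eqref{triv}, we also have $\int_{|\theta|>L}|I_w|\lesssim L^{-1/4}\int\Delta^{-1/4}\lesssim L^{-1/4}$. Therefore \eqref{effint} equals
$$P^{d-2n}\Big(J_w(P^{-2}b)\int g+O\big(L^{n+1}P^{-1}+L^{-1/4}+\delta^{-n}\eta^{1-p}\big)\Big).$$
For small $\tau$, each error term is $O(P^{-\kappa})$. \qed

\section{Optimality of the thresholds}\label{opt}

We begin with the rank condition. Let $y,z_1,\dots,z_n\in\R^{2n}$ be the variables, so that $d=2n(n+1)$, and put
$$Q_j=y\cdot Dz_j,\qquad D=\operatorname{diag}(\sqrt2,1,\dots,1).$$
For $\theta\ne0$, the form $\theta\cdot\Q=y\cdot D\sum_j\theta_jz_j$ has rank exactly $4n$. Its coefficients include both $\theta_j$ and $\sqrt2\theta_j$, so $\Q$ is totally irrational. The points with $y\ne0$ and all $z_j=0$ are regular zeros. Also $\sigma(\Q)\le1/4$ by Proposition \ref{sigma}(a), so $J_w$ is defined.

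However, $\Q$ vanishes on the coordinate subspace $\{y=0\}$, which has dimension $d-2n$. For every box $B\ni0$, the left side of \eqref{opp} is thus $\gtrsim P^{d-2n}$, with a constant independent of $B$. The same holds for $N_P(0)$ if $w\ge0$ and $w(0)>0$. Hence \eqref{opp} and \eqref{asym} fail for small $B$. Neither $\mathfrak d_{d,1}(\Q)>4n$ nor $\sigma(\Q)<1/4$ can be relaxed to allow equality.

Next, take $d=4n$ and
$$Q_j=x_{4j-3}x_{4j-2}+\sqrt2\,x_{4j-1}x_{4j}.$$
This tuple is totally irrational. It satisfies (CM), because $\det\oQ(\theta)$ is a nonzero multiple of $\prod_j\theta_j^4$. It vanishes on a coordinate subspace of dimension $2n=d-2n$, so both formulas fail for the same reason.

If $d\le2n$, then the set where $N_P(P^2y)\ne0$ has measure $O(|B|)$. For small $B$ it cannot fill a given ball, which explains the condition $d>2n$ in the mean square statement.

Finally, let $\int w\ne0$. Parseval's identity in $\ell$ gives $\sup_\ell|S_P(\alpha,\ell)|\gtrsim P^{d/2}$ for large $P$. So the estimate of Theorem \ref{mean} requires $p\ge4n/d$, and its range is sharp up to the endpoint for every tuple satisfying (CM). The region $|\alpha|\lesssim P^{-2}$ shows that the power $P^{pd-2n}$ is sharp.

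\section{Several classes of examples}\label{ex}

\subsection{Large rank and the (CM) condition}

\begin{proof}[Proof of Proposition \ref{sigma}(a), (b)]
These arguments are adapted from \cite{CLMP}. The lower bound follows from \eqref{triv}. Let $m=\mathfrak d_{d,1}(\Q)$. The $m$-th largest of the $|\mu_j(\theta)|$ is continuous and positive on the unit sphere. Hence $\Delta(\theta)\gtrsim(1+|\theta|)^m$, which gives (a).

For (b), let $s>n/d$, and choose $0<\gamma<n/d$ with $s+(d-1)\gamma>n$. For $t\ge1$ and $|\theta|=1$, we have both $\Delta(t\theta)\gtrsim t$ and $\Delta(t\theta)\ge t^d|\det\oQ(\theta)|$. Thus
$$\Delta(t\theta)^{-s}\lesssim t^{-s-(d-1)\gamma}|\det\oQ(\theta)|^{-\gamma},$$
which is integrable in polar coordinates.
\end{proof}

\subsection{Nonsingular systems}

We use Hironaka's theorem in the following form; see \cite{Hi} and \cite[Chapter 7]{AGV}. Let $D\not\equiv0$ be a real polynomial on $\R^n$. Every point has arbitrarily small neighbourhoods $U$ that admit a proper real analytic map $\pi:Y\to U$ from an $n$-manifold, with two properties. First, $\pi$ is an isomorphism over $\{D\ne0\}$. Second, near each point of $Y$ there are coordinates in which $D\circ\pi$ and $\det\pi'$ are monomials times nonvanishing functions.

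\begin{proof}[Proof of Proposition \ref{sigma}(c)]
Nonsingularity enters only through the following fact.

\smallskip
$(*)$ \emph{If $\theta\ne0$ and $W\subset\ker\oQ(\theta)$ is a subspace of dimension $l$, then the forms $Q_k|_W$ span a space of dimension at least $l$.}
\smallskip

Indeed, fewer than $l$ forms on $W\otimes\mathbb C$ have a common nonzero zero $\xi$. At such a point $\sum_k\theta_k\nabla Q_k(\xi)=\oQ(\theta)\xi=0$, so $\xi$ is not regular.

Let $D=\det\oQ$. Suppose that $D\equiv0$. Near a point $\theta\neq0$ of maximal rank, there is then a smooth vector $\xi(\theta)\ne0$ with $\oQ(\theta)\xi(\theta)=0$. Differentiating in $\theta_k$ and pairing with $\xi$ gives $Q_k(\xi)=0$ for all $k$, contrary to $(*)$. Thus $D\not\equiv0$.

Since $n/d<1$, it suffices by homogeneity to show that $|D|^{-\gamma}$ is locally integrable on $\R^n\setminus\{0\}$ for $0<\gamma<1$. Take $\pi$ as above with $0\notin U$. In a chart, let the monomials for $D\circ\pi$ and $\det\pi'$ be $\prod t_k^{N_k}$ and $\prod t_k^{\nu_k}$. By change of variables and properness, it is enough to prove that $N_k\le\nu_k+1$. We do this for $k=1$.

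Put $M(t)=\oQ(\pi(t))$. Near a suitable point $t^*$ of $\{t_1=0\}$, there is an analytic basis $e_1(t),\dots,e_d(t)$ of $\R^d$ such that
\begin{equation}\label{diag}
e_i^TMe_j=\delta_{ij}\,t_1^{m_i}u_i(t),\qquad u_i(t^*)\ne0,\quad m_1\ge\dots\ge m_d\ge0.
\end{equation}
To construct it, divide $M$ by the largest power of $t_1$ dividing all its entries. Move the base point within $\{t_1=0\}$ so that the quotient is nonzero there. Choose a vector on which its quadratic form is nonzero, complete the square, and repeat on the complement. Finally, reorder the basis.

By \eqref{diag}, we have $\sum m_i=N_1$, and $Me_i$ is divisible by $t_1^{m_i}$. Consider the vector fields
$$X_1=t_1\partial_1,\quad X_2=\partial_2,\quad\dots,\quad X_n=\partial_n.$$
Each preserves divisibility by powers of $t_1$. Applying $X_k$ to \eqref{diag}, we find that
\begin{equation}\label{div}
e_i^T(X_kM)e_j=b_{ij}\cdot X_k\pi\quad\text{is divisible by }t_1^{\min(m_i,m_j)},
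\end{equation}
where $b_{ij}(t):=\big(e_i^T(\nabla^2Q_s)e_j\big)_{s=1}^n\in\R^n$.

Let $l_0$ be the number of positive $m_i$. The vectors $e_1(t^*),\dots,e_{l_0}(t^*)$ lie in $\ker M(t^*)$. By $(*)$, for each $l\le l_0$ the vectors $b_{ij}(t^*)$ with $i,j\le l$ span at least $l$ dimensions. We can therefore choose successively $b^{(l)}\in\{b_{ij}:i,j\le l\}$, for $1\le l\le l_0$, linearly independent at $t^*$. Complete them by constant vectors to the rows of an $n\times n$ matrix $\mathbf B(t)$ that is invertible near $t^*$.

By \eqref{div}, row $l$ of $\mathbf B\cdot(X_1\pi,\dots,X_n\pi)$ is divisible by $t_1^{m_l}$ for $l\le l_0$. Its determinant, which equals $t_1\det\mathbf B\det\pi'$, is thus divisible by $t_1^{N_1}$. Hence $N_1\le\nu_1+1$.
\end{proof}

\subsection{Proof of Corollary \ref{cor}}

By Proposition \ref{sigma}, we have $\sigma(\Q)<1/4$. If $4n$ is replaced by $2n$, we have $\sigma(\Q)<1/2$. In both cases $\F=\Q$ has type $0$.

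For (1), the positive functional $w\mapsto J_w(0)$ defines a Radon measure $\nu$ on $\R^d$, and $\nu(tE)=t^{d-2n}\nu(E)$ for $t>0$. By Theorem \ref{main}(i), the measures $P^{2n-d}\sum_{\Q(x)\in B}\delta_{x/P}$ converge vaguely to $|B|\nu$. Homogeneity and local finiteness force spheres about the origin to be $\nu$-null. So \eqref{opp} holds with $c=\nu(\{|\xi|\le1\})$. A regular zero can be scaled into the open unit ball, so $c>0$ by Lemma \ref{J}.

For (2), Lemma \ref{J} and compactness provide $w\ge0$ with $\inf_KJ_w>0$. Let $B$ be an arbitrarily small cube about $0$. By Theorem \ref{main}(i), $N_P(P^2y)>0$ for all $y\in K$ once $P$ is large. Under the weaker hypothesis, Theorem \ref{main}(ii) and Chebyshev's inequality give the same conclusion outside a set of measure $o(1)$. \qed

\end{document}
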